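\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\let\epsilon=\varepsilon
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\Ob}{{\mathcal O}}
\newcommand{\Ac}{{\mathcal A}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\bu}{{\mathbf u}}
\newcommand{\bv}{{\mathbf v}}
\newcommand{\bw}{{\mathbf w}}
\newcommand{\bff}{{\mathbf f}}
\newcommand{\bA}{{\mathbf A}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ai}{Ai}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

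\title[Keller's law and the cubic resonance free region]{Keller's law and the cubic
resonance free region for analytic and Gevrey obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Keller's attenuation law for creeping rays bounds high frequency waves
outside any obstacle whose boundary is analytic, or Gevrey of order $s<3$. No convexity is
assumed, and rays may be tangent to any order. It follows that the cubic resonance free
region of Bardos, Lebeau and Rauch holds with an explicit constant, the least mean
attenuation along trapped rays. For the Dirichlet problem we also prove lower bounds.
Keller's rate is exact at the first arrival time between any two points. Every smooth
obstacle which is symmetric about an interior point has infinitely many resonances in a
cubic region. For a class of non-convex planar obstacles our constant is attained.
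\end{abstract}

\maketitle

\section{Introduction and statement of results}\label{sec:intro}

This paper concerns the distance from the real axis to the scattering resonances of an
obstacle. Let $\Ob\subset\RR^n$, $n\geq2$, be the closure of a bounded open set with smooth
boundary, such that $\Omega=\RR^n\setminus\Ob$ is connected. Let $H$ be the Dirichlet or the
Neumann realization of $-\Delta$ on $\Omega$. The resolvent
$R(\lambda)=(H-\lambda^2)^{-1}:L^2_{\rm comp}\to L^2_{\rm loc}$ continues meromorphically from
$\Im\lambda>0$ to $\Re\lambda>0$, and its poles are the resonances. Even if all light rays
escape, waves can creep along the boundary, losing energy at a rate of order
$|\lambda|^{1/3}$. The quantity of interest is therefore
\[
\beta(\Ob)=\liminf_{\substack{\lambda\text{ resonance}\\ \Re\lambda\to\infty}}
\frac{-\Im\lambda}{(\Re\lambda)^{1/3}}\in[0,\infty].
\]
For example, the resonances of the unit ball are given by Hankel functions, and in that
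case $\beta(\Ob)$ equals
\[
\alpha:=2^{-1/3}\cos(\pi/6)\,\zeta .
\]
Here $-\zeta$ is the largest zero of $\Ai$ for the Dirichlet problem and of $\Ai'$ for the
Neumann problem.

When there is no boundary, the gap at a nontrapping energy is decided by regularity.
Dencker, Sj\"ostrand and Zworski \cite{DSZ} found spectrum free discs of radius
$Mh\log(1/h)$ for smooth semiclassical symbols, and of fixed radius for analytic ones.
Xiong \cite{Xi} obtained the radius $h^{1-1/s}/C$ in the Gevrey class $\GG^s$, which is
defined by local bounds $C^{m+1}m!^s$ on the derivatives of order $m$. See Rouleux
\cite{Ro} for resonances of Gevrey potentials. Under the scaling $z=h^2\lambda^2$, a cubic
region becomes a gap of size $h^{2/3}$. This is smaller than Xiong's gap exactly when $s<3$,
so in that range one expects the geometry of the boundary to take over.

Bardos, Lebeau and Rauch \cite{BLR} and Popov \cite{Po} proved that $\beta(\Ob)>0$ for
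nontrapping analytic obstacles, using Lebeau's theorem on Gevrey 3 singularities \cite{Le}.
To our knowledge, a geometric value of the constant has been obtained only for
\emph{strictly convex} obstacles. For these, $\beta(\Ob)$ is at least $\alpha$ times the least
long time average of $\kappa^{2/3}$ along boundary geodesics, where $\kappa$ is the curvature.
This is due to \cite{BLR} and Sj\"ostrand \cite{Sj96} for analytic boundaries, and to
B.~and R.~Lascar \cite{LL} for $s<3$. For smooth strictly convex boundaries the average is
replaced by the minimum \cite{HL,SZ95,Ji}. Resonances in a cubic region are known to exist
for generic analytic strictly convex obstacles in odd dimensions \cite{BLR}, and under a
pinching condition on the curvature \cite{SZ99}. We refer to \cite{Zw} for a survey. Our aim
is to remove convexity. A wave may then leave the boundary, reflect, glide along concave
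parts and attach again, and it may pass through tangencies of any order.

\medskip
We now describe the rays. Near $\partial\Omega$ we use normal coordinates $(x,y)$, where
$x\geq0$ is the distance to $\partial\Omega$ and $y\in\RR^{n-1}$ locates the nearest boundary
point. The principal symbol of $-h^2\Delta-1$ is $\xi^2-r(x,\rho)$, with $\rho=(y,\eta)$. Put
\[
V=-\tfrac12H_r=-\tfrac12(r'_\eta\cdot\partial_y-r'_y\cdot\partial_\eta),\qquad
\kappa=\tfrac12\partial_xr .
\]
Straight motion at unit speed reads $\dot x=\xi$, $\dot\xi=\kappa$, $\dot\rho=V$. On the
glancing set $\{x=r=0\}$, the field $V$ generates the geodesic flow of $\partial\Omega$, and
$\kappa$ is the normal curvature, which is positive for a ball.

Let $\Sigma$ be $\overline\Omega\times S^{n-1}$, with directions at a boundary point identified
when they have the same tangential part. A \emph{ray} is a continuous curve $\gamma$ in
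$\Sigma$ which is a straight motion at unit speed over $\Omega$, and along which, near
$\partial\Omega$, the pair $(x,\rho)$ is Lipschitz with
\begin{equation}\label{ray}
\dot\rho=V(x,\rho),\qquad \dot x^2=r(x,\rho)\quad\text{almost everywhere}.
\end{equation}
These are the analytic rays of Sj\"ostrand \cite{Sj80}. We write $|\gamma|$ for the length
of $\gamma$, and define its \emph{action} by
\[
\Ac(\gamma)=\alpha\int_{\{t\,:\,x(t)=0\}}\max(\kappa,0)^{2/3}\,dt .
\]
In the geometrical theory of diffraction of Keller \cite{Ke,LK}, a wave of frequency $k$
travelling along $\gamma$ is damped by the factor $\exp(-\Ac(\gamma)k^{1/3})$. The rays of zero
action are the generalized bicharacteristics of Melrose and Sj\"ostrand \cite{MS}.

Fix a closed ball $\BB\supset\Ob$ and set
\begin{equation}\label{K}
\KK(\Ob)=\lim_{\ell\to\infty}\frac1\ell
\inf\{\Ac(\gamma):\gamma\text{ is a ray of length }\ell\text{ over }\BB\}.
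\end{equation}
The infimum is superadditive in $\ell$, so the limit exists and equals the supremum over
$\ell$. It is finite, since boundary geodesics are rays. It does not depend on $\BB$, since a
ray leaving $\BB$ never returns. By Lemma \ref{lem:closure} the infimum is attained. Hence
$\KK(\Ob)>0$ if and only if the generalized bicharacteristics over $\BB$ have bounded
length, that is, if and only if $\Ob$ is nontrapping.

Our main result is the following.

\begin{theo}\label{thm:gap}
Let $\partial\Omega$ be of class $\GG^s$, $1\leq s<3$. Then
\[
\beta(\Ob)\geq\KK(\Ob).
\]
More precisely, if $0\leq\beta<\KK(\Ob)$ and $\chi\in C_c^\infty(\RR^n)$, there is $C>0$ such
that the region
\[
\Re\lambda\geq C,\qquad-\beta(\Re\lambda)^{1/3}\leq\Im\lambda\leq1
\]
contains no resonances, and $\|\chi R(\lambda)\chi\|\leq\exp(C|\lambda|^{1/3})$ there.
\end{theo}

The next theorem goes in the opposite direction.

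\begin{theo}\label{thm:exist}
Consider the Dirichlet problem. Assume that $\partial\Omega$ is smooth, that $\Ob=-\Ob$, and
that $0$ is an interior point of $\Ob$.

{\rm(a)} If $\gamma$ is shortest among all curves in $\overline\Omega$ which join some point $X$
to $-X$, then $\beta(\Ob)\leq\Ac(\gamma)/|\gamma|$.

{\rm(b)} Let $n=2$, let $\partial\Omega$ be an analytic Jordan curve whose curvature is at most
$K$ in absolute value, and let $\Gamma$ be the boundary of the convex hull of $\Ob$. If each
arc of $\partial\Omega\setminus\Gamma$ has length at most $1/(10K)$, then
\[
\beta(\Ob)=\KK(\Ob)=\frac{\alpha}{|\Gamma|}\int_{\Gamma\cap\partial\Omega}\kappa^{2/3}.
\]
\end{theo}

\begin{remark}
Part {\rm(b)} applies to the non-convex obstacles $X_1^4+X_2^4\leq1+\epsilon X_1^2$ for small
$\epsilon>0$. Part {\rm(a)} shows that the exponent $1/3$ is exact for every nontrapping
analytic obstacle with this symmetry, in every dimension. We do not prove that
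$\beta(\Ob)=\KK(\Ob)$ for all analytic obstacles.
\end{remark}

We also obtain Keller's law for the Green function $R(\lambda;X,Y)$. Let $d(X,Y)$ be the
length of a shortest path from $Y$ to $X$ in $\overline\Omega$. Let $E(t,X,Y)$ be the forward
fundamental solution of $\partial_t^2+H$, which vanishes for $t<d(X,Y)$.

\begin{theo}\label{thm:keller}
Let $\partial\Omega$ be of class $\GG^s$, $1\leq s<3$, and let $X\neq Y$ be points of $\Omega$.

{\rm(a)} For every real $\beta<\KK(\Ob)$,
\[
\limsup_{k\to\infty}k^{-1/3}\log|R(k-i\beta k^{1/3};X,Y)|
\leq-\inf_\gamma\big(\Ac(\gamma)-\beta|\gamma|\big),
\]
where $\gamma$ runs over all rays from $Y$ to $X$. For nontrapping $\Ob$ one may take $\beta=0$.

{\rm(b)} Consider the Dirichlet problem, and let $\varphi\in\GG^2_c((-1,1);\RR)$ equal $1$ near
$0$. Then
\[
\lim_{\delta\to0^+}\limsup_{k\to\infty}k^{-1/3}\log\Big|\int e^{ikt}
\varphi\Big(\frac{t-d(X,Y)}\delta\Big)E(t,X,Y)\,dt\Big|=-\min_\gamma\Ac(\gamma),
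\]
where $\gamma$ runs over the shortest paths from $Y$ to $X$.
\end{theo}

The upper bounds come from a propagation theorem, Theorem \ref{thm:prop}. It concerns a
function $\omega$ on $\Sigma$ which records the microlocal size $\exp(\omega k^{1/3})$ of a
solution. As in \cite{Xi}, we combine a Toeplitz identity with a complex deformation whose
size tends to zero with $h$. We use the identity in the tangential variables, and we deform
the normal variable by solving an ordinary differential equation. The angle $\pi/3$ of the
deformation is that of Harg\'e and Lebeau \cite{HL}. No parametrix and no global escape
function are constructed. Instead we show that $\omega$ satisfies differential inequalities
in the viscosity sense \cite{CIL}, and we build the rays from these.

The lower bounds use positivity at imaginary frequencies. The Brownian motion estimate is
of the kind proved for convex obstacles by Ikeda and Kusuoka \cite{IK} and Hsu \cite{Hs}.
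The passage to real frequencies is a quantitative form of Rauch's observation \cite{Ra}
that a leading wave front must carry analytic singularities.

Section \ref{sec:FBI} collects the weighted estimates. In Section \ref{sec:deform} we
introduce the deformations and derive the inequalities for $\omega$. Section \ref{sec:prop}
contains the propagation theorem and the proofs of Theorems \ref{thm:gap} and
\ref{thm:keller}(a). The remaining statements are proved in Section \ref{sec:lower}.

\section{Gevrey operators on the FBI transform side}\label{sec:FBI}

Since the classes $\GG^s$ increase with $s$, we assume that $2<s<3$. The parameter $h$ tends
to $0$ along a sequence, and
\[
\mu=h^{-1/3}.
\]
The \emph{order} of a family of numbers $N_h\geq0$ is $\limsup\mu^{-1}\log N_h$. A family of
functions is \emph{tempered} if its norm has order less than $+\infty$, and
\emph{negligible} if its norm has order $-\infty$. Powers of $h$ do not affect orders. The
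family $\exp(-ch^{-1/s})$ is negligible because $s<3$.

We use the isometry $T:L^2(\RR^d)\to L^2(\RR^{2d})$ given by
\[
Tu(y,\eta)=c_dh^{-3d/4}\int e^{i\eta\cdot(y-y')/h-|y-y'|^2/2h}u(y')\,dy'.
\]
A \emph{weight} is a real $C^1$ function $G$, independent of $h$, which is bounded together
with its gradient. We put $\|u\|_G=\|e^{\mu G}Tu\|$. Let $S$ be the class of symbols
\[
a(\rho)=\int e^{i\rho\cdot\rho^*}d\widehat a(\rho^*),\qquad
\int e^{c|\rho^*|^{1/s}}|d\widehat a(\rho^*)|<\infty\ \text{ for some }c>0,
\]
where $\widehat a$ is a measure. A family is bounded in $S$ if these integrals are bounded
for a fixed $c$. The class $S$ is an algebra. It contains the constants, the $\GG^s_c$
functions of any subset of the variables, $(1+|\eta|^2)^{-1}$, and $(\eta_j+i)^{-1}$.

The following is a version of the Toeplitz identity in \cite[Proposition 2.1]{Xi}; see
\cite{Ma} for the analytic case. We include a proof in the form that we need.

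\begin{prop}\label{prop:toeplitz}
Let $G$ be a weight, $\psi\in C_c^\infty(\RR^{2d})$, and $A=a(y,hD)$. Uniformly for $a$ in
bounded subsets of $S$,
\begin{gather}
\|e^{\mu G}(TAu-aTu)\|\leq Ch^{1/2}\|u\|_G,\label{T1}\\
\int\psi e^{2\mu G}TAu\,\overline{Tu}
=\int\psi e^{2\mu G}\big(a-\mu h\nabla a\cdot\nabla G+i\mu hH_aG\big)|Tu|^2+O(h)\|u\|_G^2.\label{T2}
\end{gather}
\end{prop}

\begin{proof}
Put $g=Tu$, $\DD_y=hD_y-\eta$, and $\DD_\eta=-hD_\eta$. Since
$A=\int e^{iy^*\cdot y}e^{i\eta^*\cdot hD}d\widehat a$, we have
\begin{equation}\label{T3}
TAu(\rho)=\int e^{i\rho\cdot\rho^*}\big(e^{i\eta^*\cdot\DD_y}e^{iy^*\cdot\DD_\eta}g\big)(\rho)\,
d\widehat a(\rho^*),\qquad\rho^*=(y^*,\eta^*).
\end{equation}
Up to a phase, the operator in parentheses is a translation of length $h|\rho^*|$. Its
norm on $L^2(e^{2\mu G}d\rho)$ is at most $\exp(C\mu\min(1,h|\rho^*|))\leq\exp(C|\rho^*|^{1/3})$.

If $\DD^m$ is a product of $m$ components of $(\DD_y,\DD_\eta)$, the kernel of $\DD^mTT^*$ is
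bounded by $Ch^{m/2-d}e^{-|\rho-\rho'|^2/8h}$. As $g=TT^*g$ and $\mu^2h\leq1$, Schur's lemma gives
$\|e^{\mu G}\DD^mg\|\leq Ch^{m/2}\|u\|_G$. Taylor's formula for the two groups in \eqref{T3} now
yields
\[
TAu=ag+a'_\eta\cdot\DD_yg+a'_y\cdot\DD_\eta g+g',\qquad\|e^{\mu G}g'\|\leq Ch\|u\|_G .
\]
This proves \eqref{T1}. The definition of $T$ gives $\DD_yg=h\partial_\eta g=-i\DD_\eta g$. Hence
$\overline g\,\DD_yg=\frac h2(\partial_\eta-i\partial_y)|g|^2$, and
\[
\overline g\,(a'_\eta\cdot\DD_y+a'_y\cdot\DD_\eta)g=\tfrac h2(\nabla a\cdot\nabla-iH_a)|g|^2 .
\]
An integration by parts gives \eqref{T2}.
\end{proof}

For tempered $u$, let $\ord_\rho u$ be the infimum, over the neighborhoods $N$ of $\rho$, of the
order of $\|Tu\|_{L^2(N)}$. This function of $\rho$ is upper semicontinuous. For compact $N$,
the order of $\|e^{\mu G}Tu\|_{L^2(N)}$ is at most $\max_N(\ord u+G)$.

If $u$ vanishes near $y_0$, then $Tu=O(e^{-c/h})\|u\|$ in $L^2$ over a neighborhood of $y_0$.
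The same holds with $y$ and $\eta$ exchanged, if the semiclassical Fourier transform of $u$
vanishes near $\eta_0$. In particular $\ord u$ is defined for locally tempered $u$.

\begin{lemma}\label{lem:inv}
Operators with symbols bounded in $S$ do not increase $\ord_\rho u$. As a function on the
cotangent bundle, $\ord u$ is invariant under $\GG^s$ changes of coordinates.
\end{lemma}

\begin{proof}
For the first statement, apply \eqref{T1} with a weight $G\leq0$ which vanishes near $\rho$ and
is a large negative constant outside a small neighborhood of $\rho$.

Let $F$ be a $\GG^s$ diffeomorphism near $y_0$. Let $N$ be a product neighborhood of
$(F(y_0),{}^tF'(y_0)^{-1}\eta_0)$, and let $\chi\in\GG^s_c$ equal $1$ near $y_0$ and have small
support. Write $u=T^*Tu$ and split the integral over $(y',\eta')$. The set $N$ contributes
at most $C\|Tu\|_{L^2(N)}$ to $\|\chi F^*u\|$. The points with $y'$ away from $F(y_0)$ contribute
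$O(e^{-c/h})\|u\|$. For the other points, and $(y,\eta)$ near $(y_0,\eta_0)$, the kernel of
$T\chi F^*T^*$ is an integral in $y''$ with phase $F(y'')\cdot\eta'-y''\cdot\eta$. The gradient of
this phase is at least $c\langle\eta'\rangle$. With $\Lambda=\langle\eta'\rangle/h$, integrating by parts
$m$ times bounds the kernel by
\[
h^{-C}\big(C(m^s+\sqrt{m/h})/\Lambda\big)^m,
\]
where the square root accounts for the Gaussians. For $m$ a small multiple of
$\Lambda^{1/s}$ this is $O(e^{-c\Lambda^{1/s}})$, so these points make a negligible contribution.
This gives one inequality, and $F^{-1}$ gives the other.
\end{proof}

The next lemma disposes of large frequencies. We write $\rho=(\rho',\xi)$, where $\xi$ denotes
some of the momentum variables.

\begin{lemma}\label{lem:large}
Let $b(\xi)\in S$ tend to $0$ at infinity, and let $A$ be a matrix of operators with symbols
bounded in $S$. Let $u,f$ be tempered with $u=b(hD)(Au+f)$. If $Tf$ is negligible on
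$\{\rho'\in N\}$, with $N$ open, and $N'\Subset N$, then $Tu$ is negligible on
$\{\rho'\in N',\ |\xi|\geq C\}$ for some $C$.
\end{lemma}

\begin{proof}
By \eqref{T1}, $\|Au\|_G\leq C_0\|u\|_G$ for small $h$, with $C_0$ independent of $G$. Choose $C$ so
that $C_0|b|\leq\frac12$ for $|\xi|\geq C-1$. Let $G\geq0$ be a weight supported in
$\{\rho'\in N,\ |\xi|\geq C-1\}$ and equal to a constant $p$ on $\{\rho'\in N',\ |\xi|\geq C\}$. Then
\eqref{T1} gives
\[
\|u\|_G\leq(\tfrac12+o(1))\|u\|_G+C\|u\|+C\|f\|_G .
\]
So the order of $\|u\|_G$ is bounded independently of $p$. Let $p\to\infty$.
\end{proof}

We end with a comparison lemma, of a kind familiar from viscosity solutions \cite{CIL}.

\begin{lemma}\label{lem:compare}
Let $q_0,v\in\RR^m$, $c\in\RR$, $\epsilon\geq0$, $\delta>0$. Let $w<+\infty$ be upper semicontinuous on
the ball $|q-q_0|\leq(|v|+\epsilon+1)\delta$, with $w(q_0)$ finite. Assume that
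\[
v\cdot\nabla G(q)+\epsilon|\nabla G(q)|\geq c
\]
whenever $G\in C^1$ and $w+G$ has a local maximum at an interior point $q$ with
$w(q)\geq w(q_0)-(|c|+1)\delta$. Then there is $q_1$ with $|q_1-q_0+\delta v|\leq\epsilon\delta$ and
$w(q_1)\geq w(q_0)+c\delta$.
\end{lemma}

\begin{proof}
Let $c-1<c'<c$ and $G_t(q)=-p\,(|q-q_0+tv|-\epsilon t)_+^2$. Let $(q,t)$ maximize
$w(q)+G_t(q)-c't$ with $q$ in the ball and $0\leq t\leq\delta$. The maximum is at least $w(q_0)$.
Hence $w(q)\geq w(q_0)+c't$, and $q$ is an interior point when $p$ is large. Then
\[
\partial_tG_t(q)=v\cdot\nabla G_t(q)+\epsilon|\nabla G_t(q)|>c',
\]
which forces $t=\delta$. Let $p\to\infty$, and then $c'\to c$.
\end{proof}

\section{Complex deformations and local inequalities}\label{sec:deform}

Let $\partial\Omega$ be of class $\GG^s$. Put
\[
P=-h^2\Delta-(h\lambda)^2,\qquad\lambda=h^{-1}-i\beta_h\mu,\qquad\beta_h\to\beta\in\RR,
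\]
so that $(h\lambda)^2=1-2i\beta_h\mu h+O(h)$. Let $U\subset\overline\Omega$ be relatively open. We assume:
\begin{equation}\label{hyp}
\begin{gathered}
u\text{ is tempered in }H^2_{\rm loc}(U),\quad Pu\text{ is negligible in }L^2_{\rm loc}(U),\\
\text{and }u\text{ satisfies the boundary condition on }U\cap\partial\Omega .
\end{gathered}
\end{equation}

\subsection{Localization and interior points}\label{sub:loc}
We shall use the following preparation twice. Let $v$ be tempered, and suppose that
$\ord v+G$ has a finite local maximum at $q_*$, where $G\in C^1$. Subtract a constant and
$|q-q_*|^2$ from $G$. This leaves $\nabla G(q_*)$ unchanged and makes the maximum strict and
equal to $0$. Let $0\leq\psi\leq1$ be a cutoff equal to $1$ near $q_*$ and supported within a
small distance $\delta$ of $q_*$. Decrease $G$ outside $\supp\psi$, so that it becomes a weight
equal to a large negative constant outside a slightly larger set. Then
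\[
I=\int\psi e^{2\mu G}|Tv|^2
\]
has order $0$, while the integral of $e^{2\mu G}|Tv|^2$ outside any neighborhood of $q_*$ has
negative order. Pass to a subsequence along which $\mu^{-1}\log I\to0$. Every quantity of
negative order is then $O(h^\infty)I$. In such arguments $o(1)$ refers to the limit $h\to0$
followed by $\delta\to0$.

Over $U\cap\Omega$ we put $\omega(X,\Xi)=\ord_{(X,\Xi)}u$.

\begin{prop}\label{prop:interior}
We have $\omega=-\infty$ where $|\Xi|\neq1$. If $|\Xi|=1$, then
$\omega(X+t\Xi,\Xi)=\omega(X,\Xi)+\beta t$ as long as the segment stays in $U\cap\Omega$.
\end{prop}

\begin{proof}
Suppose that $\omega+G$ has a finite local maximum at $(X,\Xi)$. Let $v$ be $u$ cut off near $X$,
and let $a\in\GG^s_c(\RR^n;\RR)$ agree with $|\cdot|^2$ near $\Xi$. Then $(a(hD)-(h\lambda)^2)v$ has
order $-\infty$ near $(X,\Xi)$. The real and imaginary parts of \eqref{T2} give
\[
|\Xi|^2=1,\qquad\Xi\cdot\partial_XG+\beta=0 .
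\]
Each point $q_0$ where $\omega$ is finite is a limit of local maxima of $\omega-p|q-q_0|^2$ as
$p\to\infty$. This proves the first statement. For the second, straighten the field
$\pm\Xi\cdot\partial_X$ and apply Lemma \ref{lem:compare} with $\epsilon=0$ and $c=\mp\beta$.
\end{proof}

\subsection{Deformation of the normal variable}
We work in normal coordinates, which are of class $\GG^s$, and write $q=(x,\rho)$. Now $T$ acts
in $y$ only. For tempered families in $L^2([0,x_0]\times\RR^{n-1})$ we define $\ord_q$ as before,
using neighborhoods of $q$ in $\{x\geq0\}$. The estimates of Section \ref{sec:FBI} apply for
each $x$ and can be integrated in $x$.

Fix $q_0=(0,\rho_0)$ over $U\cap\partial\Omega$. All points below lie in a small neighborhood of
$q_0$. Let $\chi(y)\in\GG^s_c$ be a cutoff near $y_0$, and put
\[
\bu=(\chi u,hD_x\chi u),\qquad w(q)=\ord_q\bu,\qquad\omega(0,\rho)=w(0,\rho).
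\]
By Lemma \ref{lem:inv}, this definition of $\omega$ does not depend on the chart of
$\partial\Omega$. Cut off the coefficients of $P$ outside $[0,x_0]\times\supp\chi$, and cut off its symbol
for large $\eta$. We obtain
\begin{equation}\label{system}
hD_x\bu=\bA(x)\bu+\bff,\qquad\bA\text{ has the symbol }
\begin{pmatrix}0&1\\ \widetilde r-2i\beta_h\mu h&0\end{pmatrix}+h\,\mathbf b .
\end{equation}
Here $\widetilde r(x,\rho)\in S$ is real and equals $r$ near $q_0$. The matrix $\mathbf b(x,\rho)$ is
bounded in $S$ and its first row is zero. The family $\bff$ is tempered and has order
$-\infty$ near $q_0$.

Next, discard the frequencies $|x^*|>1/h$, dual to $x$, from the symbol. This changes $\bff$
by a negligible term and makes $\bA$ an entire function of $x$ with values in bounded
operators. For the remaining frequencies $\mu h|x^*|\leq|x^*|^{1/3}$. So for bounded $\tau$ the
symbol of $\bA(x+i\mu h\tau)$ and its $x$-derivatives are bounded in $S$. By Taylor's formula,
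its lower left entry is
\begin{equation}\label{taylor}
\widetilde r+i\mu h(\tau\partial_x\widetilde r-2\beta_h)+O(h)\quad\text{in }S .
\end{equation}
Let $M(z,z_0)$ solve $hD_zM=\bA(z)M$, $M(z_0,z_0)=1$. For a real function $\phi$ we set
\[
z(x)=x+i\mu h\phi(x),\qquad\bv(x)=M(z(x),x)\bu(x),\qquad w_\phi(q)=\ord_q\bv .
\]
Two profiles will be used.
\begin{itemize}
\item[(I)] $\phi(x)=\sigma x$, with a constant $\sigma\geq0$.
\item[(II)] $\phi(x)=\Phi(h^{-2/3}x)$, where $\Phi(0)=0$ and $\Phi'(t)=\sqrt3\,\chi_0(t-L)^2$. Here $L$ is a
large constant, and $0\leq\chi_0\leq1$ is a fixed smooth function equal to $1$ on $(-\infty,0]$ and
to $0$ on $[1,\infty)$. We put $\sigma=\Phi(\infty)\geq L$.
\end{itemize}
For $x>0$ let $\phi_0(x)=\lim_{h\to0}\phi(x)$. This is $\sigma x$ in case (I) and $\sigma$ in case (II).

\begin{lemma}\label{lem:deform}
The family $\bv$ is tempered, $\bv(0)=\bu(0)$, and $hD_x\bv-z'\bA(z)\bv$ has order $-\infty$ near
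$q_0$. At a point with $x=0$ we have $w_\phi=\omega$ in case {\rm(I)}, and also in case {\rm(II)} if
$r=0$ there. At a point with $x>0$,
\begin{equation}\label{wphi}
w_\phi(q)=\max_{\xi^2=r(q)}\big(\omega(q,\xi)-\phi_0(x)\xi\big),
\end{equation}
where the maximum over the empty set is $-\infty$.
\end{lemma}

\begin{proof}
Let $\phi_1,\phi_2$ be uniformly bounded, with $|\phi_1-\phi_2|\leq m$ near $q$ for small $h$. We claim
that for tempered $\bw$,
\begin{equation}\label{growth}
\ord_q\big(M(x+i\mu h\phi_1,x+i\mu h\phi_2)\bw\big)\leq\ord_q\bw+m|r(q)|^{1/2}.
\end{equation}
Let $\Lambda>|r(q)|^{1/2}$, and give $\CC^2$ the norm $(\Lambda^2|w_0|^2+|w_1|^2)^{1/2}$. The symbol of
$\bA(x+i\mu h\tau)$ then has norm at most $\Lambda+o(1)$ on a small product neighborhood $J\times N$
of $q$. Let $G(\rho)\leq0$ be a weight which vanishes near $q$ and equals $-p$ outside $N$. For
$x\in J$, \eqref{T1} gives
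\[
\|\bA\bw\|_G\leq(\Lambda+o(1))\|\bw\|_G+Ce^{-p\mu}\|\bw\| .
\]
We have $\partial_\tau M(x+i\mu h\tau,z_0)=-\mu\bA M$. So Gronwall's lemma yields first
$\|M\|\leq e^{C\mu}$, and then
\[
\|M\bw\|_G\leq e^{m\mu(\Lambda+o(1))}\|\bw\|_G+e^{(C-p)\mu}\|\bw\|,
\]
with $C$ independent of $p$. Integrating over $J$ and letting $p\to\infty$ proves \eqref{growth}.

Differentiation gives $hD_x\bv-z'\bA(z)\bv=M(z,x)\bff$, which has order $-\infty$ by
\eqref{growth}. The statements at $x=0$ follow from \eqref{growth} applied to $M$ and to
$M^{-1}$.

Let $x>0$ at $q$, and put $\bu_\tau(x)=M(x+i\mu h\tau,x)\bu(x)$ for constant $\tau$. By \eqref{growth},
$w_\phi(q)=\ord_q\bu_\tau$, where $\tau$ is the value of $\phi_0$ at $q$. We have
\[
hD_x\bu_\tau=\bA(x+i\mu h\tau)\bu_\tau+\bff_\tau,\qquad(\partial_\tau-i\mu h\partial_x)\bu_\tau=\mu\bff_\tau,
\]
with $T\bff_\tau$ negligible near $q$, uniformly for bounded $\tau$. Let $\chi_1(x)$ be a cutoff
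near $q$. Apply Lemma \ref{lem:large} to $\chi_1\bu_\tau$, with $b=(\xi+i)^{-1}$ and the FBI transform
in all the variables $(x,y)$. Together with Plancherel's formula in $\xi$, it gives
\[
\ord_q\bu_\tau=\max_{\xi\in\RR}\ord_{(q,\xi)}\bu_\tau .
\]
Let $e_\xi(z)=\exp(i\xi(x'-z)/h-(x'-z)^2/2h)$. By the second equation for $\bu_\tau$, the
$\tau$-derivative of
\[
\int\chi_1(x)\,e_\xi(x+i\mu h\tau)\,T\bu_\tau(x,\rho)\,dx
\]
involves only $\chi_1'$ and $\bff_\tau$. So it is negligible for $(x',\rho)$ near $q$ and bounded
$\xi$. Moreover
\[
e_\xi(x+i\mu h\tau)=e^{\mu\tau\xi+\mu^2h\tau^2/2}\,e_{\xi+\mu h\tau}(x).
\]
Hence $\ord_{(q,\xi)}\bu_\tau=\ord_{(q,\xi)}\bu-\tau\xi$. Finally $\ord_{(q,\xi)}\bu=\omega(q,\xi)$ by Lemma
\ref{lem:inv}, and \eqref{wphi} follows from Proposition \ref{prop:interior}.
\end{proof}

Taking $\phi=0$ in \eqref{wphi}, we see that $\omega$ is upper semicontinuous on the part of
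$\Sigma$ over $U$.

Suppose that $w_\phi+G$ has a finite local maximum at a point $q$ with $x>0$, and let $\xi$ be a
maximizer in \eqref{wphi}. Then $\omega-\phi_0\xi+G$ has a local maximum at $(q,\xi)$ along the
straight motion through that point. By Proposition \ref{prop:interior},
\begin{equation}\label{intmax}
VG+\xi\partial_xG+\beta=\phi_0'r+\phi_0\kappa\quad\text{at }q .
\end{equation}
The main estimate is the counterpart of \eqref{intmax} on the boundary.

\begin{prop}\label{prop:boundary}
Suppose that $G\in C^1$ and that $w_\phi+G$ has a finite local maximum at a point $q_*$ with
$x=0$. Then the following holds at $q_*$.

{\rm(a)} In case {\rm(I)}, we have $r\geq0$ and $VG+\sqrt r\,|\partial_xG|+\beta\geq\sigma r$.

{\rm(b)} In case {\rm(II)}, if $\kappa>0$ and $\partial_xG=0$, then
$VG+\beta\geq\alpha\kappa^{2/3}-\epsilon_L(\kappa)$. Here $\epsilon_L(\kappa)$ depends only on $L$ and $\kappa$,
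and it tends to $0$ as $L\to\infty$, locally uniformly in $\kappa>0$.
\end{prop}

\begin{proof}
Localize as in Section \ref{sub:loc}, with $\psi$ independent of $x$ for small $x$. Put
\[
(g_0,g_1)=T\bv,\quad W=\psi e^{2\mu G},\quad I_j=\iint W|g_j|^2dx\,d\rho,\quad I=I_0+I_1,\quad
z'=1+i\theta .
\]
Both boundary conditions give $g_1\overline{g_0}=0$ at $x=0$. Therefore
$\iint hD_x(Wg_1\overline{g_0}/z')=0$. Expand the derivative using the equation for $\bv$, and apply
\eqref{T2} and \eqref{taylor} for each $x$. Since $H_r=-2V$ and $\partial_xr=2\kappa$, we get
\begin{multline}\label{energy}
\iint W\Big[\big(r-\mu h\nabla_\rho r\cdot\nabla_\rho G+2i\mu h(\phi\kappa-VG-\beta_h)\big)|g_0|^2
-\frac{\overline{z'}}{z'}|g_1|^2\\
-\Big(\frac{2i\mu h\,\partial_xG}{z'}+\frac{h\theta'}{z'^2}\Big)g_1\overline{g_0}\Big]dx\,d\rho=O(h)I .
\end{multline}
Note that $\Im(-\overline{z'}/z')=2\theta/(1+\theta^2)$. Outside the integrals, coefficients are
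evaluated at $q_*$.

(a) Here $\theta=\sigma\mu h$. The real part of \eqref{energy} gives $I_1=rI_0+o(1)I$. So $r\geq0$ and
$I=O(I_0)$. The imaginary part, divided by $2\mu h$, gives
\[
\sigma I_1\leq(VG+\beta)I_0+|\partial_xG|\sqrt{I_0I_1}+o(1)I,
\]
and the claim follows.

(b) Since $\mu h=h^{2/3}$, we have $\theta=\Phi'(h^{-2/3}x)\in[0,\sqrt3]$. Also
$|h\theta'|\leq Ch^{1/3}\sqrt\theta$, with $C$ independent of $L$, and $\theta'=0$ for $x\leq Lh^{2/3}$. As
$\Re(e^{i\pi/3}\overline{z'}/z')\geq\frac12$, \eqref{energy} implies $I_1=O(I_0)$. Its imaginary part,
divided by $2\mu h$, gives
\begin{multline*}
\iint W\Big[\frac{\theta}{1+\theta^2}h^{-2/3}|g_1|^2+\phi\kappa|g_0|^2
-C\,1_{x\geq Lh^{2/3}}\,h^{-1/3}\sqrt\theta\,|g_0||g_1|\Big]dx\,d\rho\\
\leq(VG+\beta+o(1))I_0 .
\end{multline*}
For $x\geq Lh^{2/3}$ the bracket is at least $(L\kappa-C^2)|g_0|^2$.

For $x\leq Lh^{2/3}$ we have $z'=2e^{i\pi/3}$, and $z'g_1=hD_xg_0$ up to a negligible term. In the
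variable $t=2h^{-2/3}x\in[0,2L]$ the bracket becomes
\[
\tfrac{\sqrt3}4\big(|D_tg_0|^2+2\kappa t|g_0|^2\big).
\]
On this interval $W$ is independent of $t$ up to a factor $1+O(h^{1/3})$, and
$\kappa=\kappa(q_*)+o(1)$. Consider the form $\int_0^{2L}(|D_tg|^2+2\kappa t|g|^2)\,dt$ on $H^1(0,2L)$, with
the constraint $g(0)=0$ in the Dirichlet case. As $L\to\infty$, its lowest eigenvalue tends to
that of the Airy operator on the half line, which is $\zeta(2\kappa)^{2/3}$. The convergence is
locally uniform in $\kappa>0$. Since $\frac{\sqrt3}4\zeta(2\kappa)^{2/3}=\alpha\kappa^{2/3}$, this proves (b).
\end{proof}

As in Proposition \ref{prop:interior}, part (a) and \eqref{wphi} show that $w=-\infty$ where
$r<0$.

\subsection{Hyperbolic and diffractive points}
A boundary point of $\Sigma$ is \emph{hyperbolic} if $r>0$, and \emph{diffractive} if $r=0$ and
$\kappa>0$. The remaining boundary points form the closed set
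\[
\Sigma_0=\{x=r=0,\ \kappa\leq0\}.
\]
At a hyperbolic or diffractive point $q_0$, let $\omega_-(q_0)$ be the limit of $\omega$ along the
straight line arriving at $q_0$. If $(q,\xi)\in\Sigma$ is near $q_0$ and $\xi\leq0$, the backward line
from $(q,\xi)$ lies in $x>0$ during a fixed time interval $[-t_0,0)$. Using Proposition
\ref{prop:interior}, and semicontinuity at time $-t_0$, we see that $\omega_-$ is upper
semicontinuous and that
\begin{equation}\label{incoming}
\limsup_{q\to q_0,\ x>0,\ \xi\leq0}\omega(q,\xi)\leq\omega_-(q_0).
\end{equation}

\begin{prop}\label{prop:step}
{\rm(a)} If $q_0$ is hyperbolic, then $\omega(q_0)\leq\omega_-(q_0)$.

{\rm(b)} If $q_0$ is diffractive and $\omega(q_0)>\omega_-(q_0)$, then for all small $\delta>0$
\[
\omega(e^{-\delta V}q_0)\geq\omega(q_0)+\int_{-\delta}^0\big(\alpha\kappa^{2/3}(e^{tV}q_0)-\beta\big)\,dt .
\]
\end{prop}

\begin{proof}
(a) Suppose not. By \eqref{incoming} there are $\epsilon,c>0$ and a half ball
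$N=\{|q-q_0|\leq\delta\}$ on which $r+x\kappa\geq c$, and on which $\omega(q,\xi)\leq\omega(q_0)-2\epsilon$ whenever
$x>0$ and $\xi\leq0$. Use profile (I) and $G=-p|\rho-\rho_0|^2-p'x^2$. Choose $p$, then $\sigma$, then
$p'$, so that
\[
p\delta^2>\max_Nw-\omega(q_0)+\epsilon,\qquad c\sigma>\beta+\max_N|VG|,\qquad
\sigma x-p'x^2\leq\epsilon-px^2 .
\]
This is possible because $VG$ does not involve $p'$.

Let $q$ maximize $w_\phi+G$ on $N$. The maximum is at least $\omega(q_0)$. Since $w_\phi\leq w+\sigma x$, we
have $|q-q_0|<\delta$. If $x>0$ at $q$, the maximizer $\xi$ in \eqref{wphi} must be positive, so
$\xi\partial_xG\leq0$. If $x=0$, then $\partial_xG=0$. By \eqref{intmax} or Proposition
\ref{prop:boundary}(a) we get $VG+\beta\geq c\sigma$, a contradiction.

(b) Let $G_0(\rho)\in C^1$, and suppose that the restriction of $\omega+G_0$ to the glancing set has a
local maximum at $q_0$. We claim that
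\begin{equation}\label{sub}
VG_0+\beta\geq\alpha\kappa^{2/3}\quad\text{at }q_0 .
\end{equation}
We may assume that the maximum is strict. Use profile (II) and
\[
G=G_0-p(x^2+e^2),\qquad e(\rho)=r(0,\rho).
\]
Let $q_p$ maximize $w_\phi+G$ on a small closed neighborhood of $q_0$. The function $w_\phi$ is upper
semicontinuous and equals $\omega$ on the glancing set. Hence, as $p\to\infty$,
\[
q_p\to q_0,\qquad p(x^2+e^2)(q_p)\to0,\qquad w_\phi(q_p)\to\omega(q_0).
\]
Since $Vr=0$, we have $Ve=O(x)$, and so $VG(q_p)\to VG_0(q_0)$.

Suppose that $x>0$ at $q_p$. As $r(q_p)\to0$, \eqref{incoming} shows that the maximizer $\xi$ in
\eqref{wphi} is positive for large $p$. Then \eqref{intmax} gives $VG+\beta\geq L\kappa$ at $q_p$. If
instead $x=0$ at $q_p$, Proposition \ref{prop:boundary}(b) applies. Letting $p\to\infty$ and then
$L\to\infty$ proves \eqref{sub}.

By the semicontinuity of $\omega_-$, the inequality $\omega>\omega_-$ persists at all nearby glancing
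points where $\omega\geq\omega(q_0)-C\delta$, if $\delta$ is small. So the claim holds at those points too.
Solve $VF=\alpha\kappa^{2/3}-\beta$ on the glancing set, straighten $V$, and apply Lemma
\ref{lem:compare} to $\omega+F$ with $\epsilon=c=0$.
\end{proof}

\section{Propagation and proofs of Theorems \ref{thm:gap} and \ref{thm:keller}(a)}\label{sec:prop}

We first record the local form of a ray. Where $x>0$ we have $\ddot x=\kappa$. So on each
component of $\{t:x(t)>0\}$, the function $x$ is strictly monotone near a hyperbolic point
and strictly convex near a diffractive point. In both cases $\{t:x(t)=0\}$ is locally an
interval. By \eqref{ray}, this interval is a single time in the hyperbolic case. Thus, away
from $\Sigma_0$, a ray is locally a segment, or two segments joined by a reflection, or an
arc of a boundary geodesic with tangent segments attached.

Near a glancing point with $\kappa<0$ we have $e=r(0,\rho)\geq cx$ and $\dot e=O(x)$. By Gronwall's
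lemma, a ray through such a point is locally a boundary geodesic. At glancing points with
$\kappa=0$ we need no description.

\begin{lemma}\label{lem:closure}
Let $q_j=(x_j,\rho_j)$ be uniformly Lipschitz curves converging uniformly to $q$. Assume that
$q_j$ comes from a ray, except on finitely many intervals of length $\delta_j\to0$. Assume that
each such interval has an endpoint mapped to $\Sigma_0$, and that $|\dot\rho_j-V(q_j)|\to0$
uniformly on these intervals. Then $q$ comes from a ray, whose action is at most the lower
limit of the total actions of the ray parts of $q_j$.

In particular, rays of a given length over $\BB$ form a compact set, on which $\Ac$ is lower
semicontinuous.
\end{lemma}

\begin{proof}
The equation $\dot\rho=V$ passes to the limit. Near a time where $q(t)\notin\Sigma_0$, the curves
$q_j$ come from rays for large $j$, and they have the form described above. So does their
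limit, and the actions converge on a small interval around that time. On the set of times
where $q(t)\in\Sigma_0$ we have $x=r=0$, so $\dot x^2=r$ almost everywhere there. This set does not
contribute to the action. The last statement follows from the Arzel\`a--Ascoli theorem.
\end{proof}

\begin{theo}\label{thm:prop}
Assume \eqref{hyp}, and let $\omega$ be finite at a point $q$ of $\Sigma$ over $U$. Then there is a
ray $\gamma:(-\ell,0]\to\Sigma$ over $U$, with $\gamma(0)=q$, such that
\begin{equation}\label{main}
\omega(\gamma(-t))\geq\omega(q)+\Ac(\gamma|_{[-t,0]})-\beta t,\qquad0\leq t<\ell .
\end{equation}
Either $\ell=\infty$, or the base point of $\gamma(-t)$ tends to a point outside $U$ as $t\to\ell$.
\end{theo}

\begin{proof}
Call a ray satisfying \eqref{main} admissible. Concatenations and increasing unions of
admissible rays are admissible. A ray of finite length has a limit in $\Sigma$. If this limit
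lies over $U$, then \eqref{main} holds there by semicontinuity. By Zorn's lemma it therefore
suffices to find a short admissible ray ending at any point $q_0$ where $\omega$ is finite. For
$q_0\notin\Sigma_0$ this is provided by Propositions \ref{prop:interior} and \ref{prop:step}.

Let $q_0\in\Sigma_0$. Within distance $C\delta$ of $q_0$ we have $r=O(\delta)$ and $V=V(q_0)+O(\delta)$. Use
\eqref{intmax} and Proposition \ref{prop:boundary}(a) with $\phi=0$. They show that $w$, extended
by $-\infty$ to $x<0$, satisfies the hypothesis of Lemma \ref{lem:compare} with $v=(0,V(q_0))$,
$\epsilon=C\sqrt\delta$ and $c=-\beta$. We get a point $q_1$ with
\[
|q_1-q_0+\delta v|\leq C\delta^{3/2},\qquad w(q_1)\geq\omega(q_0)-\beta\delta .
\]
By \eqref{wphi}, $q_1$ lifts to a point of $\Sigma$ where $\omega=w(q_1)$. Call the straight passage
from $q_0$ back to $q_1$, in time $\delta$, a jump. The constants are locally uniform in $q_0$.

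Fix a small $t_0>0$. Going backwards from $q_0$, alternate jumps with maximal admissible rays,
possibly of length zero, until time $-t_0$ is reached. Each such ray either reaches that time
or stops at a point of $\Sigma_0$, so there are finitely many steps. Outside the jumps, the
resulting curve satisfies \eqref{main} with the total action of its ray parts. Let $\delta\to0$
along a sequence for which the curves converge. By Lemma \ref{lem:closure} the limit is a
ray. The convergence holds in $\Sigma$, since over $\Omega$ the curves are segments. The upper
semicontinuity of $\omega$ and the lower semicontinuity of the action show that the limit is
admissible.
\end{proof}

We need two further facts. First, Lemma \ref{lem:large} with $b=(1+|\Xi|^2)^{-1}$ gives, for
$X\in U\cap\Omega$,
\begin{equation}\label{local}
\inf_{\delta>0}\ \ord\|u\|_{L^2(B(X,\delta))}\leq\max_{|\Xi|=1}\omega(X,\Xi).
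\end{equation}
Second, off the diagonal the free resolvent $R_0(\lambda)$ has the kernel $e^{i|X-X'|/h}b(X,X')$,
where $b$ is holomorphic and tempered in a fixed complex neighborhood. By non-stationary
phase, its FBI transform in $X$ is locally uniformly negligible away from
$\Xi=(X-X')/|X-X'|$. Suppose that $u=R_0(\lambda)g$ outside a ball, where $g$ is tempered and has
fixed compact support. Then
\begin{equation}\label{outgoing}
\omega(X,\Xi)=-\infty\quad\text{if }|X|\text{ is large and }X\cdot\Xi\leq0 .
\end{equation}
In that case the rays of Theorem \ref{thm:prop} stay over a fixed ball.

\begin{proof}[Proof of Theorem \ref{thm:gap}]
We show that $\|\chi R(\lambda)\chi\|$ is tempered along every sequence of non-resonant points
$\lambda=h^{-1}-i\beta_h\mu$ with $\beta_h\to\beta<\KK(\Ob)$. This implies the theorem. Indeed, if $\chi=1$
near $\Ob$, this norm is unbounded near each resonance.

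Suppose not. After passing to a subsequence, there are a ball $\BB$, with $\Ob$ in its
interior, and a negligible $f$ supported in $\BB$, such that $u=R(\lambda)f$ has norm $1$ in
$L^2(\BB\cap\Omega)$. If $\chi_1$ is supported inside $\BB$ and equals $1$ near $\Ob$, then
\[
(1-\chi_1)u=R_0(\lambda)\big((1-\chi_1)f+[\Delta,\chi_1]u\big).
\]
This and elliptic regularity give \eqref{hyp} with $U=\overline\Omega$, and \eqref{outgoing}.

We check that $\omega$ is finite somewhere. Otherwise $u$ is negligible on compact subsets of
$\Omega$, by \eqref{local}. In a boundary chart, $T\bu$ is then negligible on $|\eta|\leq p$ for each $p$.
Since $h\nabla u$ is bounded in $L^2$ near $\partial\Omega$, the region $|\eta|>p$ contributes $O(1/p)$ to
the norm of $u$. This contradicts the normalization.

Theorem \ref{thm:prop} now gives a ray of infinite length over a fixed ball, where $\omega$ is
bounded above. By \eqref{K}, the right side of \eqref{main} is at least
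$(\KK(\Ob)-\beta-o(1))t$ as $t\to\infty$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:keller}{\rm(a)}]
We allow any sequence $\lambda=h^{-1}-i\beta_h\mu$ with $\beta_h\to\beta$. Let $u=R(\lambda;\cdot,Y)$ and
$u_0=R_0(\lambda;\cdot,Y)$. With a cutoff $\chi$ near $Y$,
\[
u=\chi u_0+u_1,\qquad u_1=R(\lambda)[\Delta,\chi]u_0 .
\]
By the preceding proof $u_1$ is locally tempered. So $u$ satisfies \eqref{outgoing}, and
\eqref{hyp} with $U=\overline\Omega\setminus\{Y\}$. The order of $u_0$ over a point $X'$ is at most
$\beta|X'-Y|$. Hence $\omega$ is bounded above over each ball.

Let $\omega(X,\Xi)$ be finite, and follow the ray of Theorem \ref{thm:prop} backwards. As before,
\eqref{main} bounds its length, so it reaches $Y$. Suppose that the limit of $\omega$ at $Y$ along
the ray is positive. Near $Y$ the value of $\omega$ on the ray is then the order of $u_1$, which
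solves $Pu_1=0$ there. Proposition \ref{prop:interior} carries this order straight through $Y$.
On the other side $u_0$ has order $-\infty$, since the direction points towards $Y$. So the ray
continues, with \eqref{main} still valid, and we apply Theorem \ref{thm:prop} again.

The times between two passages through $Y$ are bounded below, and the total length is
bounded. So we end with a ray $\gamma$ from $Y$ to $X$ along which the limit of $\omega$ at $Y$ is at
most $0$. By \eqref{main},
\[
\omega(X,\Xi)\leq\beta|\gamma|-\Ac(\gamma).
\]
We conclude by \eqref{local} and the elliptic estimate $|u(X)|\leq Ch^{-n/2}\|u\|_{L^2(B(X,h))}$.
\end{proof}

\section{Lower bounds and proofs of Theorems \ref{thm:exist} and \ref{thm:keller}(b)}\label{sec:lower}

From now on the boundary condition is Dirichlet's. Let $\gamma:[0,\ell]\to\overline\Omega$ be a shortest
path between its endpoints, parametrized by arc length. By \cite{ABB}, $\gamma$ is $C^{1,1}$. Its
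acceleration vanishes in $\Omega$, and at almost every time of contact it is normal to
$\partial\Omega$ and points into $\Ob$. In particular $\gamma$ is a ray.

Choose a Lipschitz unit vector $\nu(t)$ which equals the gradient of the distance to
$\partial\Omega$ whenever $\gamma(t)$ is close to $\partial\Omega$. Then $\ddot\gamma=-\kappa(t)\nu(t)$, where
$\kappa(t)\geq0$ is bounded and measurable, and $\Ac(\gamma)=\alpha\int_0^\ell\kappa^{2/3}dt$. For small $z$,
\begin{equation}\label{inside}
\nu(t)\cdot z>C|z|^2\quad\Longrightarrow\quad\gamma(t)+z\in\Omega .
\end{equation}

\begin{lemma}\label{lem:brown}
Let $\partial\Omega$ be smooth. For each $\delta>0$ there is $\epsilon\in(0,\delta)$ such that, for large $k$,
\[
R\big(ik;\gamma(\ell)+k^{-2/3}z',\gamma(0)+k^{-2/3}z\big)\geq
\exp\Big(-k\ell-\big(\tfrac2{\sqrt3}\Ac(\gamma)+\delta\big)k^{1/3}\Big)
\]
whenever $|z-4\epsilon\nu(0)|\leq\epsilon$ and $|z'-4\epsilon\nu(\ell)|\leq\epsilon$.
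\end{lemma}

\begin{proof}
The kernel of $\exp(-\ell H/2k)$ is the transition density, at time $\ell$, of Brownian motion with
generator $\Delta/2k$, killed on $\partial\Omega$. Write its path as
$\gamma(t)+k^{-2/3}Z(k^{1/3}t)$. Apply the Cameron--Martin formula and integrate by parts. Between
the two given points, the kernel equals
\[
k^{2n/3}\exp\Big(-\frac{k\ell}2-k^{1/3}\big(\dot\gamma(\ell)\cdot z'-\dot\gamma(0)\cdot z\big)\Big)\,J(z,z').
\]
Here $J$ is the density at $z'$ of a standard Brownian motion $Z$ started at $z$, restricted to
the event that the path stays in $\Omega$, and weighted by
\[
\exp\Big(-k^{1/3}\int_0^\ell\kappa(t)\,\nu(t)\cdot Z(k^{1/3}t)\,dt\Big).
\]

Fix large $L$ and $\tau$. Divide $[0,\ell]$ into equal intervals of length $\tau'k^{-1/3}$, where
$\tau\leq\tau'\leq2\tau$. On the $j$th interval let $\nu_j$ be a value of $\nu$ and $\kappa_j$ the mean of
$\kappa$. During that interval, restrict $Z$ to the cylinder
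\[
Q_j=\{\epsilon<\nu_j\cdot Z<L,\ |Z-(\nu_j\cdot Z)\nu_j|<L\}.
\]
For large $k$ the path then stays in $\Omega$, by \eqref{inside}. The step function $\kappa_j\nu_j$
tends to $\kappa\nu$ in $L^1$. So substituting it in the weight changes the exponent by
$o(k^{1/3})$.

Let $\Lambda(\kappa_j)$ be the first Dirichlet eigenvalue of $-\frac12\Delta+\kappa_j\nu_j\cdot Z$ on $Q_j$.
Between points of $B(4\epsilon\nu_j,2\epsilon)$, the heat kernel of this operator at time $\tau'\geq1$ is at
least $c(\epsilon,L)e^{-\tau'\Lambda(\kappa_j)}$. Indeed, after multiplication by $e^{\tau'\Lambda}$ the kernel is
positive and continuous, and as $\tau'\to\infty$ it converges to the product of the ground states,
uniformly for bounded $\kappa_j$. Use the Markov property, with $Z$ restricted to
$B(4\epsilon\nu(t),\epsilon)$ at each interior division point $t$. We get
\[
\log J\geq-k^{1/3}\Big(\int_0^\ell\Lambda(\kappa(t))\,dt+\frac{C(\epsilon,L)}\tau+o(1)\Big).
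\]
As $\epsilon\to0$ and $L\to\infty$, $\Lambda(\kappa)$ converges boundedly to
$2^{-1/3}\zeta\kappa^{2/3}=\frac2{\sqrt3}\alpha\kappa^{2/3}$. Choose $\epsilon$ and $L$, and then $\tau$. The kernel of
$\exp(-\ell H/2k)$ is then at least
\[
\exp\Big(-\frac{k\ell}2-\big(\tfrac2{\sqrt3}\Ac(\gamma)+\tfrac\delta2\big)k^{1/3}\Big).
\]
At the same two points, this bound holds with any $k'\in[k,k+1]$ in place of $k$. Now use
$R(ik)=\int_0^\infty e^{-k^2t}e^{-tH}dt$ and keep only the times $t=\ell/2k'$.
\end{proof}

\begin{lemma}\label{lem:PL}
Let $v$ be a real tempered distribution supported in $[\ell,\infty)$, and let
$\varphi\in C_c^\infty(\RR;\RR)$ equal $1$ near $\ell$. If $A>0$ and
$\langle v,\varphi e^{ikt}\rangle=O(e^{-Ak^{1/3}})$ as $k\to+\infty$, then
\[
\langle v,e^{-kt}\rangle=O\big(\exp(-k\ell-\tfrac2{\sqrt3}Ak^{1/3})\big).
\]
\end{lemma}

\begin{proof}
The function $F(\lambda)=e^{-i\lambda\ell}\langle v,\varphi e^{i\lambda t}\rangle$ is polynomially bounded for
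$\Im\lambda\geq0$. Since $v$ and $\varphi$ are real, $F(\lambda)\exp(\frac2{\sqrt3}A(-i\lambda)^{1/3})$ is bounded on
$\RR$. By the Phragm\'en--Lindel\"of theorem it is bounded in the upper half plane. Take
$\lambda=ik$, and note that $\langle v,(1-\varphi)e^{-kt}\rangle=O(e^{-k(\ell+c)})$ for some $c>0$.
\end{proof}

We put $\widehat\varphi(\lambda)=\int e^{-i\lambda t}\varphi(t)\,dt$. If $\varphi\in\GG^2_c$ is supported in $[t_1,t_2]$, then
\begin{equation}\label{PW}
|\widehat\varphi(\lambda)|\leq C\exp\big(\max(t_1\Im\lambda,t_2\Im\lambda)-c|\lambda|^{1/2}\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:keller}{\rm(b)}]
Let $\ell=d(X,Y)$ and $\varphi_\delta(t)=\varphi((t-\ell)/\delta)$. Let $A_0$ be the least action of a shortest
path, and let $m_\delta$ be the upper limit in the statement. Recall that
$R(\lambda;X,Y)=\langle E,e^{i\lambda t}\rangle$ for $\Im\lambda>0$.

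Near $(X,Y)$, Harnack's inequality gives $|\nabla\log R(ik;\cdot,\cdot)|\leq Ck$. So Lemma
\ref{lem:brown} implies
\[
R(ik;X,Y)\geq\exp\big(-k\ell-(\tfrac2{\sqrt3}A_0+o(1))k^{1/3}\big).
\]
By Lemma \ref{lem:PL}, $m_\delta\geq-A_0$ for every $\delta$.

For the opposite bound, let $b>0$ and write
\[
\langle E,\varphi_\delta e^{ikt}\rangle=\frac1{2\pi}\int_{\Im\lambda=bk^{1/3}}
\widehat{\varphi_\delta}(\lambda-k)R(\lambda;X,Y)\,d\lambda .
\]
The Green function is polynomially bounded for $\Im\lambda\geq1$. By \eqref{PW}, the part
$|\Re\lambda-k|\geq k^{3/4}$ is therefore negligible. On the rest, part (a) holds uniformly with
$\beta=-b$, since it was proved along all sequences with $\beta_h\to\beta$. Hence
\[
m_\delta\leq b\delta-\inf_\gamma\big(\Ac(\gamma)+b(|\gamma|-\ell)\big),
\]
where $\gamma$ runs over all rays from $Y$ to $X$. By Lemma \ref{lem:closure}, the infimum tends
to $A_0$ as $b\to\infty$. Let $\delta\to0$ and then $b\to\infty$.
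\end{proof}

For Theorem \ref{thm:exist} we use Sj\"ostrand's local trace formula \cite{Sj97}, in the form
given in \cite{PZ,BP}. Let $H'\geq0$ be a compactly supported black box perturbation of
$H_0=-\Delta$ on $\RR^n$, in the sense of \cite{SZ91}. Assume that its reference operator has
$O(k^n)$ eigenvalues below $k^2$. Write $\tr_{\rm bb}g(H')$ for the trace of $g(H')-g(H_0)$, taken
in the black box sense. Let $\epsilon>0$ be small, and let $\chi\in C_c^\infty(\RR)$ equal $1$ near
$[1-\epsilon,1+\epsilon]$ and be supported close to that interval. For $f$ holomorphic near
$\{|z-1|\leq2\epsilon\}$, and uniformly in $f$ as $k\to\infty$,
\begin{equation}\label{trace}
\tr_{\rm bb}(\chi f)(k^{-2}H')=\sum_{|\lambda^2/k^2-1|<\epsilon}f(\lambda^2/k^2)
+O(k^n)\sup_{\substack{\epsilon/2\leq|z-1|\leq2\epsilon\\ \Im z\leq0}}|f(z)| .
\end{equation}
The sum is over the resonances of $H'$ with $\Re\lambda>0$, and it has $O(k^n)$ terms.

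\begin{proof}[Proof of Theorem \ref{thm:exist}{\rm(a)}]
Let $\ell=|\gamma|=\min_Xd(X,-X)>0$, and consider
\[
v(t)=\int_\Omega\cos(t\sqrt H)(X,-X)\,dX .
\]
By finite speed of propagation, only $|X|\leq|t|/2$ contributes. So $v$ is a real tempered
distribution, and it vanishes for $|t|<\ell$. In Lemma \ref{lem:brown} we can arrange that
$\nu(\ell)=-\nu(0)$ and take $z'=-z$. Since $R(ik;\cdot,\cdot)\geq0$, we get
\begin{equation}\label{twisted}
\langle1_{t>0}v,e^{-kt}\rangle=k\int_\Omega R(ik;X,-X)\,dX
\geq\exp\big(-k\ell-(\tfrac2{\sqrt3}\Ac(\gamma)+o(1))k^{1/3}\big).
\end{equation}

Split $H=H^+\oplus H^-$ and $H_0=H_0^+\oplus H_0^-$ into even and odd parts. Put
$H'_\pm=H^\pm\oplus H_0^\mp$. Outside a large ball centered at $0$, adding the even and odd
components identifies the Hilbert space of $H'_\pm$ with $L^2$, and $H'_\pm$ with $-\Delta$. So these
are black box operators as above. Their resonances in $\Re\lambda>0$ are resonances of $\Ob$. For
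$g\in C_c^\infty((0,\infty))$ we have $\int g(H_0)(X,-X)\,dX=2^{-n}g(0)=0$, and hence
\[
\int_\Omega g(H)(X,-X)\,dX=\tr_{\rm bb}g(H'_+)-\tr_{\rm bb}g(H'_-).
\]

Let $0<\beta<\beta(\Ob)$; if there is no such $\beta$, there is nothing to prove. Let
$\varphi\in\GG^2_c((\ell-\epsilon,\ell+\epsilon);\RR)$ equal $1$ near $\ell$, and put $f(z)=\widehat\varphi(k\sqrt z-k)$. By
\eqref{PW}, the even function
\[
\lambda\longmapsto\int\varphi(t)e^{ikt}\cos(t\lambda)\,dt-\tfrac12(\chi f)(\lambda^2/k^2)
\]
is $O(e^{-c\sqrt k})$ in every Schwartz seminorm. The supremum in \eqref{trace} satisfies the same
bound. For large $k$, each resonance in the sum has $-\Im\lambda\geq\beta(1-\epsilon)^{1/3}k^{1/3}$.
Applying \eqref{trace} to $H'_\pm$ and using \eqref{PW}, we obtain
\[
\langle v,\varphi e^{ikt}\rangle=O\big(\exp(-(\ell-\epsilon)(1-\epsilon)\beta k^{1/3})\big).
\]
Lemma \ref{lem:PL} and \eqref{twisted} give $(\ell-\epsilon)(1-\epsilon)\beta\leq\Ac(\gamma)$. Let $\epsilon\to0$ and
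$\beta\to\beta(\Ob)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}{\rm(b)}]
Put $a=\Ac(\Gamma)/|\Gamma|\leq\alpha K^{2/3}$. A curve from $X$ to $-X$, followed by its image under
$X\mapsto-X$, winds around $\Ob$ an odd number of times. Its convex hull then contains $\Ob$, so its
length is at least $|\Gamma|$. Thus half of $\Gamma$ is a minimizer in part (a). Together with
Theorem \ref{thm:gap}, this gives $\KK(\Ob)\leq\beta(\Ob)\leq a$. It remains to prove that
$\KK(\Ob)\geq a$.

A long ray over $\BB$ stays in the convex hull, except for initial and final parts of bounded
length. We discard these, and a further length $1/K$ at each end. The part of $\overline\Omega$ in
the hull consists of $\Gamma$ and finitely many pockets. Each pocket is bounded by an arc of
$\partial\Omega\setminus\Gamma$ and a segment of $\Gamma$, which we call its lid. Take the lid horizontal,
with the pocket below it. The tangent of the arc makes an angle at most $1/10$ with the lid,
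and the depth is at most $1/(100K)$.

Let $(v_1,v_2)$ be the velocity of the ray in a pocket. The curvature has finitely many zeros.
So the times of tangency at such points are isolated, and the velocity is continuous at
them. Elsewhere the ray consists locally of segments, reflections and boundary arcs.
Reflections increase $v_2$ and change $v_1$ by at most $1/5$. On boundary arcs,
$\dot v_2\geq-\max(\kappa,0)\geq-K$.

If $v_2\geq\frac12$ at some time, then $v_2\geq\frac14$ until the ray crosses the lid and leaves the
hull, which takes time at most $1/(25K)$. This is excluded. Reversing time excludes
$v_2\leq-\frac12$. So $|v_1|\geq\sqrt3/2$ and $v_1$ has constant sign. The ray therefore crosses the
pocket from one end to the other, in time at most $1/(5K)$. At both ends $v_2=0$, since the
ray stays in the hull.

Let $\Theta\leq1/5$ be the integral of $\max(\kappa,0)$ over the boundary arcs of such a crossing. Then
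$|v_2|\leq\Theta$ throughout. The crossing is longer than the lid by
\[
\int(1-|v_1|)\,dt\leq\int v_2^2\,dt\leq\Theta/K,
\]
while its action is at least $\alpha K^{-1/3}\Theta\geq a\Theta/K$. So replacing each crossing by the lid
does not increase $\Ac(\gamma)-a|\gamma|$. After this replacement the ray runs around $\Gamma$, where
$\Ac(\gamma)-a|\gamma|$ is bounded. Hence $\Ac(\gamma)\geq a|\gamma|-C$ for all rays over $\BB$, and
$\KK(\Ob)\geq a$.
\end{proof}

\end{document}
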